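\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\ob}{\overline\beta}
\newcommand{\db}{\overline\Delta}

\title{The Bayer--Macr\`{\i}--Toda inequality on Fano manifolds\\ of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Bayer--Macr\`{\i}--Toda inequality, with no correction term, is shown to hold on every Fano manifold of Picard number one, dimension $n\geq 3$ and index at least $n-2$. The reason is that the inequality passes to cyclic covers, and from a threefold section to the ambient variety. In dimension three, where the inequality is due to Li, we strengthen it and find the optimal constant for each Fano threefold of Picard number one. We also show that the inequality fails on a Calabi--Yau threefold of Picard number one.

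\medskip\noindent\textbf{Keywords.} tilt stability, Fano manifolds, cyclic covers, Bogomolov--Gieseker type inequality
\end{abstract}

\section*{Introduction}

Bayer, Macr\`{\i} and Toda \cite{BMT} conjectured an upper bound for the third Chern character of a tilt-stable complex. After the cases of $\mathbf P^3$ \cite{Ma} and the quadric \cite{Sch1}, Li \cite{Li1} proved it for all Fano threefolds of Picard number one. It fails on the blow-up of $\mathbf P^3$ at a point \cite{Sch2}, and much of the later work concerns weaker forms. With a correction term it holds on all anticanonically polarized Fano threefolds \cite{BMSZ,Pi}; see \cite{LM} for singular ones. On a restricted range of parameters it holds on the quintic \cite{Li2}, and a weak form holds on Calabi--Yau double and triple solids \cite{Ko}. Stability conditions are now known to exist on every projective manifold \cite{Li3}. Building on this, Li, Liu, Perry and Zhao \cite{LLPZ} proved the inequality in every dimension, up to a positive correction term.

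We improve the theorem of \cite{Li1} in two directions. We extend the uncorrected inequality to all dimensions, and we find its optimal form in dimension three.

\medskip
\textbf{Notations}: Let $X$ be a smooth complex projective variety of dimension $n\geq3$, and let $H$ be an ample $\mathbb Q$-divisor. For $b\in\mathbb R$ put
\[v_j^b(E)=\frac{H^{n-j}\,(e^{-bH}\ch(E))_j}{H^n},\qquad v_j=v_j^0,\qquad \mu=\frac{v_1}{v_0},\qquad \db=v_1^2-2v_0v_2.\]
We write $\mu^\pm$ for the extreme Harder--Narasimhan (HN) slopes of a sheaf. The sheaves with $\mu^->b$ form $\cT_b$, those with $\mu^+\leq b$ form $\cF_b$, and $\Coh^b(X)=\langle\cT_b,\cF_b[1]\rangle$. For $\alpha>0$, tilt stability on this heart is defined by
\[\nu_{\alpha,b}=f_b/v_1^b,\qquad f_b=v_2^b-\tfrac{\alpha^2}{2}v_0,\]
with $\nu_{\alpha,b}=+\infty$ if $v_1^b=0$. The words ``stable'' and ``semistable'' refer to tilt stability unless preceded by $\mu$. We say that $(X,H)$ \emph{satisfies BMT} if, for all $\alpha>0$ and $b$,
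\[v_3^b(E)\leq\tfrac{\alpha^2}{6}\,v_1^b(E)\quad\text{for every $\nu_{\alpha,b}$-semistable $E$ with }\nu_{\alpha,b}(E)=0.\]
This depends only on the ray spanned by the numerical class of $H$.

\begin{theorem}\label{thm:main}
Every Fano manifold of Picard number one, dimension $n\geq3$ and index at least $n-2$ satisfies BMT.
\end{theorem}

For $n=3$ the condition on the index is empty and this is Li's theorem, which we use in the proof. In higher dimension it covers all del Pezzo and Mukai manifolds of Picard number one, for example the Gushel--Mukai varieties.

An object with $\db>0$ is \emph{$\ob$-stable} if $v_2^{\ob}(E)=0$ for some $\ob\in\mathbb R$ and $E$ is stable at all $(\alpha,b)$ near $(0,\ob)$. Li's theorem is stated as $v_3^{\ob}(E)\leq0$; by \cite[Theorem 5.4]{BMS} this limit form is equivalent to BMT.

\begin{theorem}\label{thm:sharp}
Let $X$ be a Fano threefold with $\mathrm{Pic}(X)=\mathbb ZH$, index $i$ and degree $d=H^3$. Every $\ob$-stable object with $\db>0$ satisfies
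\[v_3^{\ob}(E)\leq-\gamma_X\,v_1^{\ob}(E)<0,\]
and some such object gives equality. The constant $\gamma_X$ is as follows.
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
(i,d)&(4,1)&(3,2)&(2,1)&(2,2)&(2,3)&(2,4)&(2,5)\\\hline
\gamma_X&\frac13&\frac1{12}&\frac56&\frac13&\frac16&\frac1{12}&\frac1{20}
\end{array}\]
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
i=1,\ d&2&4&6&8&10&12&14&16&18&22\\\hline
\gamma_X&\frac13&\frac5{24}\text{ or }\frac1{12}&\frac1{12}&\frac1{12}&\frac1{20}&\frac1{24}&\frac1{28}&\frac1{48}&\frac1{36}&\frac{16-\sqrt{22}}{594}
\end{array}\]
For $(i,d)=(1,4)$ it is $\frac5{24}$ on quartics and $\frac1{12}$ on double quadrics.
\end{theorem}

This term has the opposite sign to the corrections in \cite{BMSZ,Pi,LLPZ}. It is specific to the limit $\alpha\to0$: the sheaf $\cO_S$, for $S\in|H|$, gives equality in BMT at $\alpha=\frac12$.

Theorem \ref{thm:main} comes from two statements which assume nothing about the canonical class or the Picard number.

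\begin{theorem}\label{thm:perm}
Let $(X,H)$ be a smooth polarized variety of dimension $n\geq3$.
\begin{enumerate}
\item[(a)] Let $\pi:X'\to X$ be the cyclic cover $z^m=s$, where $s\in H^0(L^m)$ defines a smooth divisor and $L$ is numerically a positive multiple of $H$. If $(X,H)$ satisfies BMT, so does $(X',\pi^*H)$.
\item[(b)] Let $Y\subset X$ be a smooth threefold which is a complete intersection of $n-3$ divisors, each numerically a positive multiple of $H$. If $(Y,H|_Y)$ satisfies BMT, so does $(X,H)$.
\end{enumerate}
\end{theorem}

\begin{cor}
Let $X$ be obtained from a Fano threefold of Picard number one by a sequence of covers as in (a), for instance a Calabi--Yau double cover. Then $X$ satisfies BMT. Hence it carries the whole family of Bridgeland stability conditions of \cite[Theorem 8.2]{BMS}, for every $\alpha>0$.
\end{cor}

\textbf{The idea of the proof:} To each torsion-free sheaf $V$, stable or not, we attach a number $\delta_\alpha(V)$. It is obtained by integrating an analogue of the Chern degree function of Lahoz and Rojas \cite{LR}. BMT turns out to be equivalent to $\delta_\alpha\leq0$. This number is superadditive in exact sequences and invariant under twists, and Theorem \ref{thm:perm}(a) follows at once.

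For (b) we follow the usual proof of the Bogomolov inequality in higher dimension and restrict to divisors of large degree. Their threefold sections degenerate to cyclic covers of $Y$, so they satisfy BMT. The work lies in showing that $\delta_\alpha$ is almost preserved by the restriction.

Theorem \ref{thm:sharp} refines the Euler characteristic argument of \cite{Li1}. For $i\geq2$ and $(i,d)\neq(2,5)$ the bound can be read off from that argument, and only its optimality is new. The other cases need finer information on the Chern characters of stable objects.

\medskip
\textbf{Organization:} Section \ref{sec1} lists the results we use. Section \ref{sec2} introduces $\delta_\alpha$ and treats cyclic covers. Theorems \ref{thm:perm}(b) and \ref{thm:main} are proved in Section \ref{sec3}, and Theorem \ref{thm:sharp} in Section \ref{sec4}. Section \ref{sec5} contains the example below.

\medskip
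\textbf{Other varieties:} We do not know whether all Fano manifolds of Picard number one and index less than $n-2$ satisfy BMT. For $n\geq4$ the inequality concerns $\ch_3$ only, and does not by itself produce Bridgeland stability conditions. If index zero is allowed, then $n-2$ cannot be lowered to $n-3$ in Theorem \ref{thm:main}:

\begin{prop}\label{prop:cy}
There is a smooth projective threefold of Picard number one with $K_X=0$ and $H^1(\cO_X)=0$ which does not satisfy BMT.
\end{prop}

The example is not simply connected.

\section{Fano manifolds and tilt stability}\label{sec1}

\subsection{Threefold sections and the HRR formula}\label{sec1.1}

Let $X$ be Fano with $\mathrm{Pic}(X)=\mathbb ZH$, dimension $n\geq4$ and index at least $n-2$. A general member of $|H|$ is smooth, by Kobayashi--Ochiai, Fujita and Mella; see \cite{IP,Me}. By adjunction and the Lefschetz theorem it is a manifold of the same kind in dimension $n-1$. Sections of $H$ on it lift to $X$, because $H^1(\cO_X)=0$. Hence $n-3$ members of $|H|$ cut out a smooth Fano threefold of Picard number one.

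Now let $n=3$, and put $P(t)=\chi(\cO((t-1)H))/d$. For $i=4,3,2,1$ this polynomial is, respectively,
\[\frac{t(t+1)(t+2)}6,\quad \frac{t(t+1)(2t+1)}{12},\quad \frac{t^3-t}6+\frac td,\quad (2t-1)\Big(\frac{t(t-1)}{12}+\frac1d\Big).\]
If $(v_0^\beta,\dots,v_3^\beta)(E)=(r,c,0,e)$, then Hirzebruch--Riemann--Roch gives
\begin{equation}\label{eq:hrr}
\chi(E(-H))/d=e+P'(\beta)c+P(\beta)r.
\end{equation}

We use the classification of these threefolds \cite{IP} and their \emph{Mukai bundles}; see \cite{BKM,BF,Ku}. These are $\mu$-stable exceptional bundles $U$ with $\chi(U(-H))=0$. The pair $(v_0,v_1)$ is $(2,1)$ for $(i,d)=(2,5),(1,10),(1,14),(1,18)$. It is $(3,1)$ for $(1,16),(1,22)$, and $(5,2)$ for $(1,12)$.

\subsection{Walls in tilt stability}

For the following facts see \cite{BMT}, \cite[Sections 2--4 and Appendix B]{BMS} and \cite[Section 2.2]{LLPZ}. HN filtrations exist, and semistable objects have $\db\geq0$. Let $E$ be semistable at $(\alpha,b)$ with finite slope $\nu$. Put $\rho=\sqrt{\nu^2+\alpha^2}$ and $t_\pm=b+\nu\pm\rho$. The \emph{wall} of $E$ is the semicircle with endpoints $t_\pm$. Both endpoints are increasing functions of $\nu$.

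\begin{enumerate}
\item[(T1)] $E$ is semistable along its wall, and stable along it if it is stable at one point. It has a finite filtration with stable factors of slope $\nu$. Stability is open in $(\alpha,b)$.
\item[(T2)] $\mu^+(\mathcal H^{-1}E)\leq t_-$ and $\mu^-(\mathcal H^0E)\geq t_+$.
\item[(T3)] $E$ has the same $v_0,v_1,v_2$ as $pe^{t_+H}-qe^{t_-H}$, for some $p,q\geq0$. If a stable object becomes strictly semistable of finite slope, the pairs $(p,q)$ of its stable factors are not all proportional, and each factor has smaller $\db$.
\item[(T4)] Let $G$ be torsion-free and $\mu$-stable. For $\alpha\gg0$, $G$ is stable if $b<\mu(G)$, and $G[1]$ is stable if $b>\mu(G)$ and $G$ is reflexive. For $G=\cO(kH)$ this holds for all $\alpha$. Conversely, an object of nonzero rank and finite slope which is semistable for $\alpha\gg0$ is a torsion-free $\mu$-semistable sheaf, or has $\mu$-semistable $\mathcal H^{-1}$ and $\mathcal H^0$ supported in codimension at least two.
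\end{enumerate}

Pullback by a finite surjective map of smooth varieties preserves $\mu$-semistability, so it is exact on the hearts $\Coh^b$. It also preserves the numbers $v_j^b$. We need two further theorems.

\begin{theorem}[{\cite[Theorem 1.1]{LLPZ}}]\label{thm:llpz}
For every $(X,H)$ there is a constant $\mathsf C$ such that $v_3^b(E)\leq(\frac{\alpha^2}6+\mathsf C)v_1^b(E)$ for all $\alpha,b$ and all $\nu_{\alpha,b}$-semistable $E$ of slope zero.
\end{theorem}

The error term in \cite{LLPZ} is $\mathsf C\sqrt{\db}$, which is at most $\mathsf Cv_1^b$ at slope zero.

\begin{theorem}[{\cite[Proposition 27.1]{BLMNPS}}]\label{thm:gen}
Consider a smooth projective family of polarized threefolds over a smooth complex curve. If one closed fibre satisfies BMT, so does a very general closed fibre.
\end{theorem}

The reference gives BMT for the generic fibre. Applied after finite base changes, it gives BMT for the geometric generic fibre. As an abstract polarized scheme, this is isomorphic to a very general closed fibre.

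\section{The defect of a sheaf and cyclic covers}\label{sec2}

In Sections \ref{sec2} and \ref{sec3} we take $H$ integral and write $\cO(k)=\cO(kH)$. Fix $\alpha>0$ and put $g_b=v_3^b-\frac{\alpha^2}2v_1^b$. Then $\partial_bg_b=-f_b$ and $\partial_bf_b=-v_1^b$.

Let $V$ be a torsion-free sheaf, and let $V_b$ be its largest subsheaf in $\cT_b$. A subobject of $V_b$ in $\Coh^b(X)$ is the same thing as
\begin{equation}\label{eq:sub}
\text{a map of sheaves $A\to V$ with $A\in\cT_b$ and kernel in $\cF_b$.}
\end{equation}
Such an $A$ is torsion-free, so the tilt HN slopes of $V_b$ are finite. Let $V_b^>\subset V_b^\geq$ be the steps of the HN filtration made of the factors with $\nu>0$ and with $\nu\geq0$. Put
\[u_V(b)=f_b(V_b^>)=\max\{f_b(A): A\text{ as in \eqref{eq:sub}}\}.\]

\begin{lemma}\label{lem:step}
(a) For $b'$ close to $b$, we have $V_{b'}^>=V_b^>$ if $b'\geq b$, and $V_{b'}^>=V_b^\geq$ if $b'<b$.

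(b) $V_b^>=0$ for $b\geq\mu^+(V)$. If $V$ is the cokernel of a map $\cO(-k')^{N'}\to\cO(-k)^N$, then $V_b^>=V$ for $b<\min(-k',-k-\alpha)$.
\end{lemma}

\begin{proof}
(a) Refine the HN filtration of $V_b$ to one with stable factors. These remain stable at $b'$. A nonzero slope keeps its sign, and a zero slope takes the sign of $b-b'$. So the part of positive slope of $V_b\in\Coh^{b'}(X)$ is as stated.

It remains to compare $V_b$ with $V_{b'}$. They are equal if $b'\geq b$. If $b'<b$, then $V_{b'}/V_b$ is zero or $\mu$-semistable of slope $b$. Any subobject of it has $\mu$-slopes in $(b',b]$. By the Bogomolov inequality it has $f_{b'}\leq0$ once $b-b'\leq\alpha$. So this quotient adds nothing of positive slope.

(b) The first claim is clear. In the second case $V$ is a quotient in $\Coh^b(X)$ of $\cO(-k)^N$, which is semistable of positive slope.
\end{proof}

Thus $b\mapsto V_b^>$ has finitely many jumps, and $u_V$ is continuous and piecewise quadratic. Define the \emph{defect} of $V$ by
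\[\delta_\alpha(V)=g_b(V)-\int_b^\infty u_V(t)\,dt\qquad(b\ll0).\]
The function $g_b(V_b^>)-\int_b^\infty u_V$ has derivative zero between the jumps and vanishes for $b\gg0$. Hence the defect does not depend on $b$, and
\begin{equation}\label{eq:jumps}
\delta_\alpha(V)=\sum_{b\in\mathbb R}g_b(V_b^\geq/V_b^>).
\end{equation}

\begin{lemma}\label{lem:defect}
(a) If $0\to V'\to V\to V''\to0$ is an exact sequence of torsion-free sheaves, then $\delta_\alpha(V)\geq\delta_\alpha(V')+\delta_\alpha(V'')$.

(b) The defect is invariant under automorphisms preserving $H$, and under twisting by line bundles numerically proportional to $H$.

(c) If $\pi:X'\to X$ is finite and surjective, with $X'$ smooth and polarized by $\pi^*H$, then $\delta_\alpha(\pi^*V)\leq\delta_\alpha(V)$.
\end{lemma}

\begin{proof}
(a) Taking cohomology with respect to $\Coh^b(X)$ gives an exact sequence $0\to V'_b\to V_b\to V''_b$. So a subobject of $V_b$ is an extension of a subobject of $V''_b$ by one of $V'_b$. Therefore $u_V\leq u_{V'}+u_{V''}$.

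(b) Automorphisms change nothing, and a twist translates the variable $b$ in both $g_b$ and $u_V$.

(c) The data \eqref{eq:sub} pull back, so $u_{\pi^*V}\geq u_V$.
\end{proof}

\begin{prop}\label{prop:equiv}
If $(X,H)$ satisfies BMT, then $\delta_\alpha(V)\leq0$ for all $\alpha$ and all torsion-free $V$. Otherwise $\delta_\alpha(V)>0$ for some $\alpha$ and some reflexive $V$.
\end{prop}

\begin{proof}
The first claim follows from \eqref{eq:jumps}, since $V_b^\geq/V_b^>$ is semistable of slope zero.

Suppose that BMT fails. We begin as in \cite[Section 5]{BMS}. Choose a stable counterexample $E$ with minimal $\db$. Decrease $\alpha$ along the curve $b=\beta(\alpha)$ on which $\nu_{\alpha,b}(E)=0$. Along this curve
\[\frac{d}{d\alpha}\Big(v_3^b-\frac{\alpha^2}6v_1^b\Big)(E)=-\frac{\alpha\,\db(E)}{3v_1^b(E)}\leq0.\]
If $E$ became strictly semistable, one of its stable factors would be a counterexample with smaller $\db$. So $E$ remains stable. Both $\beta(\alpha)$ and $v_1^{\beta(\alpha)}(E)$ stay bounded. Hence there is $\epsilon>0$ with $g_{\beta(\alpha)}(E)\geq\epsilon$ for all small $\alpha$.

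Next we replace $E$ by a sheaf. Fix $k\gg0$, and choose $N$ elements of $\Ext^1(E,\cO(k))$ which generate $\sExt^1(E,\cO(k))$. They define a triangle
\[\cO(k)^N\to V\to E\qquad\text{with}\qquad\sExt^1(V,\cO)=0.\]
This vanishing shows that $\mathcal H^{-1}V\subset\mathcal H^{-1}E$ has rank zero, so $V$ is a sheaf. It also shows that $V$ has no torsion in codimension one. A sheaf supported in codimension at least two has slope $+\infty$, so it has no nonzero map to $E$ or to $\cO(k)$. Thus $V$ is torsion-free. By the vanishing again, it is locally free in codimension two.

We compute its defect for small $\alpha$. At $\beta=\beta(\alpha)$ we have $V_\beta^>=\cO(k)^N$ and $V_\beta^\geq=V$. By Lemma \ref{lem:step}(a) there is no jump to the left of $\beta$, since at the nearest one we would have $V_b^>=V$. At the first jump $b$ to the right of $\beta$ we have $V_b^\geq=\cO(k)^N$. This object is semistable, so $b=k-\alpha$ and $V_b^>=0$, and no further jump occurs. By \eqref{eq:jumps},
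\[\delta_\alpha(V)=g_\beta(E)-N\alpha^3/3,\]
which is positive for small $\alpha$.

Finally, $V^{\vee\vee}/V$ is supported in codimension at least three. Hence $u_{V^{\vee\vee}}=u_V$ by \eqref{eq:sub}, and $g_b(V^{\vee\vee})\geq g_b(V)$. So $\delta_\alpha(V^{\vee\vee})>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perm}(a)]
Let $\sigma$ generate the Galois group. In the total space of $\pi^*L$, the scheme $X'\times_XX'$ is the sum of the graphs of $1,\sigma,\dots,\sigma^{m-1}$. Each graph is cut out by a section of the pullback of $L$. So for every torsion-free $V$ on $X'$, the sheaf $\pi^*\pi_*V$ has a filtration with factors
\[(\sigma^j)^*V\otimes\pi^*L^{-j},\qquad 0\leq j<m.\]
(Filtrations of this kind are used in \cite{Li3} to descend stability conditions.) Lemma \ref{lem:defect} and Proposition \ref{prop:equiv} give
\[m\,\delta_\alpha(V)\leq\delta_\alpha(\pi^*\pi_*V)\leq\delta_\alpha(\pi_*V)\leq0.\]
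By Proposition \ref{prop:equiv}, $X'$ satisfies BMT.
\end{proof}

\section{Dimension $n\geq4$ case}\label{sec3}

Let $n\geq4$, and let $\iota:D\hookrightarrow X$ be a smooth member of $|mH|$, polarized by $H|_D$. Restriction of torsion-free sheaves to $D$ preserves $v_0,\dots,v_3$. We must show that a sheaf which destabilizes $V|_D$ essentially comes from $X$. To do so we apply Theorem \ref{thm:llpz} to its pushforward. This idea is due to Feyzbakhsh and Thomas \cite{FT} in the case of line bundles. Lemma \ref{lem:walls} is modelled on the wall estimates of \cite{Li2}.

Let $F$ be torsion-free on $D$, and put $T=\iota_*F$. A subobject of $T$ in $\Coh^b(X)$ is a sheaf $A$ with a map to $T$ whose kernel $K=\mathcal H^{-1}(T/A)$ is torsion-free. In particular the tilt HN slopes of $T$ are finite. Since the equation of $D$ kills $T$, we have inclusions
\begin{equation}\label{eq:incl}
A_{\rm tors}\subset T,\qquad (A/A_{\rm tors})(-m)\subset K.
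\end{equation}

\begin{lemma}\label{lem:walls}
Let $F$ be $\mu$-semistable of slope $\mu$, and let $W$ be the semicircle over $[\mu-m,\mu]$. At a point inside $W$, the walls of all HN factors of $T$ have their endpoints in $[\mu-m,\mu]$.
\end{lemma}

\begin{proof}
Put $b_0=\mu-m/2$, so that $\nu_{\alpha,b}(T)=b_0-b$. Take $\alpha>m/2$, and let $A$ be the part of $T$ of positive slope at $(\alpha,b_0)$. By (T2), $\mu^-(A)>\mu$ and $\mu^+(K)<\mu-m$. By \eqref{eq:incl}, $A$ has rank zero and is a subsheaf of $T$. As $F$ is $\mu$-semistable, $A=0$. By (T1), $T$ is therefore semistable at every point outside $W$.

Suppose $T$ is unstable at a point inside $W$. The wall of its first HN factor has centre greater than $b_0$. Along that wall the factor is semistable, has greater slope than $T$, and maps nontrivially to $T$. So the wall cannot leave the half-disc bounded by $W$. The same argument applies to the last factor, and the endpoints are monotone in the slope.
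\end{proof}

\begin{prop}\label{prop:ext}
For each $C>0$ there are $m_0$ and a bounded family of reflexive sheaves on $X$ with the following property. Let $m\geq m_0$, and let $F$ be torsion-free on $D$, with rank $0<r\leq C$, $\mu$-slopes in $[-C,C]$ and $v_2(F)\geq-C$. Then $F^{\vee\vee}\cong(R|_D)^{\vee\vee}$ for a member $R$ of the family.
\end{prop}

\begin{proof}
Implied constants depend only on $X$, $H$ and $C$. We work at $(\alpha,b)=(m/4,-m/2)$ and write $f=f_b$. The Bogomolov inequality gives $v_2(F)=O(1)$. By Grothendieck--Riemann--Roch,
\[v_1^b(T)=rm,\qquad f(T)=m\,v_1(F),\qquad v_3^b(T)=rm^3/24+O(m).\]
Let $E_j$ be the HN factors of $T$, with slopes $\nu_j$ and weights $c_j=v_1^b(E_j)$. For a function $h$ write $\langle h\rangle=\sum c_jh(\nu_j)$.

\emph{Step 1: comparison with a model.} Let the HN factors $F_k$ of $F$ have ranks $r_k$ and slopes $\mu_k$. Put $x_k^\pm=m/2\pm\mu_k$ and
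\[\langle h\rangle_0=\sum_{k,\pm}r_kx_k^\pm\,h\Big(\pm\frac{(x_k^\pm)^2-\alpha^2}{2x_k^\pm}\Big).\]
The two slopes attached to $k$ are those for which $t_+=\mu_k$ and $t_-=\mu_k-m$. By Lemma \ref{lem:walls}, the HN slopes of $\iota_*F_k$ lie between them. The total weight and the mean slope of $\iota_*F_k$ agree with those of the two terms.

For $h(\nu)=\max(\nu-\sigma,0)$, the number $\langle h\rangle$ is the maximum of $f-\sigma v_1^b$ over subobjects. It is therefore subadditive in exact sequences, and convexity gives $\langle h\rangle\leq\langle h\rangle_0$. Equality holds for affine $h$. Taking combinations, we get
\begin{equation}\label{eq:convex}
\langle h\rangle\leq\langle h\rangle_0\qquad\text{for every convex }h.
\end{equation}
We also see that $|\nu_j|\leq\frac3{16}m+O(1)$. Hence the endpoints of the wall of $E_j$ satisfy $|t_\pm-b|\geq m/9$.

\emph{Step 2: the third Chern character.} Put $\psi(\nu)=\frac16(\sqrt{\nu^2+\alpha^2}+|\nu|)^2$. Let $\xi=pe^{t_+H}-qe^{t_-H}$ be the class attached to $E_j$ by (T3). The difference $v_3^t(E_j)-v_3^t(\xi)$ is independent of $t$. By Theorem \ref{thm:llpz} at the top of the wall, it is at most $\mathsf C\rho(p+q)$. Since $c_j=p(t_+-b)+q(b-t_-)$, this bound is $O(c_j)$, and $v_3^b(\xi)\leq c_j\psi(\nu_j)$. Summing over $j$ gives
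\[\langle\psi\rangle\geq rm^3/24-O(m)=\langle\psi\rangle_0-O(m).\]
The function
\[\psi(\nu)-\tfrac\alpha3|\nu|=\tfrac16\big(\alpha^2+2\nu^2+2|\nu|(\sqrt{\nu^2+\alpha^2}-\alpha)\big)\]
is convex. Apply \eqref{eq:convex} to it and divide by $\alpha/3$. This gives
\begin{equation}\label{eq:abs}
\sum c_j|\nu_j|\geq\langle|\nu|\rangle_0-O(1)=\tfrac3{16}rm^2-O(1).
\end{equation}
Let $A$ be the part of $T$ of positive slope, and let $K=\ker(A\to T)$. Then $2f(A)=\sum c_j|\nu_j|+f(T)$, so
\begin{equation}\label{eq:fA}
\tfrac3{32}m^2v_0(A)+\tfrac m2v_1(A)+v_2(A)=f(A)\geq\tfrac3{32}m^2r+\tfrac m2v_1(F)-O(1).
\end{equation}

\emph{Step 3: the rank of $A$.} If $E_j$ is not a torsion sheaf, then $c_j\geq m/9$ by (T2). As $\sum c_j=rm$, inequality \eqref{eq:abs} and the upper bound for the slopes then force $|\nu_j|=\frac3{16}m+O(1)$. By (T2) again,
\[\mu^-(A)\geq-O(1),\qquad\mu^+(K)\leq-m+O(1).\]
By \eqref{eq:incl}, all $\mu$-slopes of $A/A_{\rm tors}$ are $O(1)$. Let $a=v_0(A)=v_0(K)$, and let $\iota_*I\subset T$ be the image of $A$. Then
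\begin{equation}\label{eq:rank}
v_1(A_{\rm tors})+a(m-O(1))\leq v_1(A)-v_1(K)=m\,\mathrm{rk}\,I\leq mr,
\end{equation}
so $a\leq r$. We have $f(A_{\rm tors})\leq O(m)$ because $A_{\rm tors}\subset T$. The Bogomolov inequality gives $f(A/A_{\rm tors})\leq\frac3{32}m^2a+O(m)$. So \eqref{eq:fA} forces $a=r$. If $A_{\rm tors}$ were nonzero it would have $v_1\geq m$. Hence \eqref{eq:rank} shows that $A$ is torsion-free and $\mathrm{rk}\,I=r$. Thus $I$ is the quotient of $A|_D$ by its torsion.

\emph{Step 4: conclusion.} Put $R=A^{\vee\vee}$. Then $R|_D$ is torsion-free, and $I$ is a subsheaf of full rank of both $R|_D$ and $F$. On $D$, put $\lambda=v_1(R|_D/I)\geq0$ and $\lambda'=v_1(F/I)\geq0$. Then $v_1(A)=v_1(F)+\lambda-\lambda'$. Since $R/A$ surjects onto $\iota_*(R|_D/I)$, we have $v_2(A)\leq v_2(R)-m\lambda$. Now \eqref{eq:fA} gives
\[v_2(R)-\tfrac m2(\lambda+\lambda')\geq-O(1).\]
The Bogomolov inequality gives $v_2(R)\leq O(1)$. So $v_2(R)=O(1)$ and $\lambda+\lambda'=O(1/m)$. By the Lefschetz theorem $\mathrm{Pic}(D)=\mathrm{Pic}(X)$, so $\lambda,\lambda'\in\frac1{H^n}\mathbb Z$. Both vanish for large $m$, and $(R|_D)^{\vee\vee}=I^{\vee\vee}=F^{\vee\vee}$.

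The rank, the $\mu$-slopes and $v_2$ of $R$ are bounded. The Bogomolov inequality for its HN factors and the Hodge index theorem leave finitely many numerical classes for $c_1(R)$. Such reflexive sheaves form a bounded family by Maruyama's theorem; see \cite[Theorem 4.4]{La}.
\end{proof}

Let $V$ be reflexive on $X$, and write it as the kernel of a map $\cO(l)^M\to\cO(l')^{M'}$. Call $D$ \emph{admissible} if it is smooth and contains no associated point of the cokernel. Then $V|_D$ is the kernel of the restricted map, so it is reflexive.

\begin{prop}\label{prop:res}
For any sequence of admissible divisors $D_m\in|mH|$,
\[\delta_\alpha(V)\leq\liminf_{m\to\infty}\delta_\alpha(V|_{D_m}).\]
\end{prop}

\begin{proof}
Write $D=D_m$. By Lemma \ref{lem:step}(b), all these defects can be computed by integrating over one interval $[b_0,l]$. On it, $0\leq u_{V|_D}(b)\leq u_{\cO_D(l)^M}(b)\leq M(l-b)^2/2$. By Fatou's lemma it suffices to prove, for fixed $b<l$, that
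\begin{equation}\label{eq:goal}
u_{V|_D}(b)\leq u_V(b)+O(1/m).
\end{equation}

Let $F=(V|_D)_b^>$, which we may assume is nonzero. Its $\mu$-slopes lie in $(b,l]$, and $v_1^b(F)\leq M(l-b)$. The Bogomolov inequality gives
\[0<2f_b(F)\leq(l-b)v_1^b(F)-\alpha^2v_0(F).\]
So its rank is bounded, and $v_2(F)$ is bounded below. Proposition \ref{prop:ext} provides $R$ in a bounded family, and a map
\[\phi:R|_D\subset F^{\vee\vee}\to V|_D.\]
It agrees with $F\to V|_D$ in codimension one. Hence $R|_D\in\cT_b$ and $\ker\phi\in\cF_b$.

Let $\eta\in D$ be a point of codimension three in $X$. The stalk of $F^{\vee\vee}/R|_D$ at $\eta$ is $H^1_\eta(R|_D)\subset H^2_\eta(R)$. By local duality its length is at most that of $\sExt^1(R,\cO)_\eta$. Therefore
\[f_b(F)\leq f_b(F^{\vee\vee})\leq f_b(R)+v_3(\sExt^1(R,\cO))/m=f_b(R)+O(1/m).\]

Next we lift $\phi$ to $X$. Let $J$ be the annihilator of $\sExt^1(R,V)$; its zero locus has codimension at least three. By boundedness, $J(k)$ is globally generated for some $k$ independent of $R$. By the Enriques--Severi--Zariski lemma, $H^0$ and $H^1$ of the reflexive sheaf $\mathcal Hom(R,V)(-j)$ vanish for $j\gg0$, uniformly in $R$. So for large $m$, the group $\Ext^1(R,V(k-m))$ embeds in $H^0(\sExt^1(R,V)(k-m))$.

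For $w\in H^0(J(k))$, the obstruction to lifting $w\phi$ lies in this group and has zero image. Thus $w\phi$ lifts to $\Phi_w:R\to V(k)$. The map $w'\Phi_w-w\Phi_{w'}$ vanishes on $D$, so it comes from $\Hom(R,V(2k-m))=0$. The maps $\Phi_w/w$ therefore glue away from the zero locus of $J$. By reflexivity they extend to $\Phi:R\to V$, and $\Phi|_D=\phi$.

A torsion-free quotient of $R$ of slope at most $b$ would restrict to a quotient of $R|_D$ of the same slope. A saturated subsheaf of $\ker\Phi$ of slope greater than $b$ would restrict to a subsheaf of $\ker\phi$. Neither is possible, so $\Phi$ is as in \eqref{eq:sub}. Hence $f_b(R)\leq u_V(b)$, and \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perm}(b) and Theorem \ref{thm:main}]
We use induction on $n$; there is nothing to prove for $n=3$. Write $Y=Y_1\cap Z$, where $Z$ is the intersection of the other $n-4$ divisors. Then $Z$ is a smooth fourfold near $Y$. Rescaling $H$, we may assume $Y_1=\{s=0\}$ with $s\in H^0(\cO(1))$. Fix $\alpha>0$ and a reflexive sheaf $V$ on $X$.

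For $m\gg0$ choose a general $w\in H^0(\cO(m))$. Let $z$ be the fibre coordinate on the total space of $\cO_Z(1)$. We use the classical degeneration to a cyclic cover, going back to Mori:
\[\{s=tz,\ z^m=w\},\qquad t\in\mathbb A^1.\]
This family is finite over $Z\times\mathbb A^1$. Its fibre at $t=0$ is a smooth cyclic cover of $Y$, which satisfies BMT by part (a). It is cut out transversally, so the family is smooth near $t=0$. For $t\neq0$ the fibre is $D_t\cap Z$, where $D_t=\{s^m=t^mw\}\subset X$.

Take $t$ very general. By Theorem \ref{thm:gen}, $D_t\cap Z$ satisfies BMT. The divisor $D_t$ is admissible, because the member $\{w=0\}$ of the pencil is. By induction $D_t$ satisfies BMT, so $\delta_\alpha(V|_{D_t})\leq0$. Letting $m\to\infty$, Proposition \ref{prop:res} gives $\delta_\alpha(V)\leq0$. By Proposition \ref{prop:equiv}, $X$ satisfies BMT.

Theorem \ref{thm:main} follows by applying \cite[Theorem 0.1]{Li1} to the threefold section of Section \ref{sec1.1}.
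\end{proof}

\section{Dimension $3$ case}\label{sec4}

In this section $X$ is as in Theorem \ref{thm:sharp}.

\subsection{Bounds for the Chern characters}

The \emph{point} of an object of nonzero rank is $(x,y)=(v_1/v_0,v_2/v_0)$. If $y\leq x^2/2$, put $s=\sqrt{x^2-2y}$ and $I=[x-s,x+s]$. The next lemma is the minimal discriminant argument of \cite[Proposition 3.2]{Li1}, in the form we need; compare \cite[Section 3]{BMSZ}.

\begin{lemma}\label{lem:min}
Let $\Omega\subset\{0<x<1,\ y\geq0\}$ be convex. Assume that whenever $\Omega$ contains a point with interval $I$, it contains $(t,t^2/2)$ for all $t\in I\cap(0,1)$. Suppose $\Omega$ contains the point of an object which is semistable of finite slope at some $(\alpha,b)$ with $b\leq1$.

Then $\Omega$ contains the point of a $\mu$-stable reflexive sheaf $G$ such that $G$ is stable whenever $b<\mu(G)$, and $G[1]$ is stable whenever $\mu(G)<b\leq1$. If $I(G)\subset[0,1)$, then $\chi(G,G)\leq1$.
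\end{lemma}

\begin{proof}
Let $E$ be such a semistable object, and use (T3). If its rank is positive, then $q<p$, and some stable factor has a ratio $q/p$ no larger. The point of this factor lies on the segment from the point of $E$ to $(t_+,t_+^2/2)$. Here $t_+\leq x$, and $t_+$ equals $x$ or is interior to $I(E)\subset[0,\infty)$. So the factor has its point in $\Omega$. For negative rank the same holds with $t_-$, since $x\leq t_-<b\leq1$.

Among the stable objects of this kind choose one with minimal $\db$. By (T3) and the previous paragraph, it is stable on its whole side of the line $b=x$, within $b\leq1$. By (T4) it yields a $\mu$-semistable sheaf. The reflexive hull $G$ of a suitable $\mu$-stable factor has the same $x$, no smaller $y$ and no larger absolute rank. So its point lies in $\Omega$ and $\db(G)$ is again minimal. By (T4) and minimality, $G$ and $G[1]$ are stable as claimed.

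Suppose $I(G)\subset[0,1)$. At $b=1-i$ and small $\alpha$, the slope of $G$ exceeds that of $G(-i)[1]$. By Serre duality $\Ext^2(G,G)=0$, and so $\chi(G,G)\leq1$.
\end{proof}

Let $G$ be as in the last assertion, and put $(k,c)=(v_0,v_1)(G)$. Then $k\geq2$ and $\chi(G,G)=k^2(1-i\,d\,s^2/2)$. Hence either $s^2\geq2/(id)$, or $\chi(G,G)=1$. In the second case
\begin{equation}\label{eq:exc}
s^2=\frac2{id}\Big(1-\frac1{k^2}\Big),\qquad\text{and}\qquad k\mid 1+\tfrac d2c^2\ \text{ if }i=1.
\end{equation}
As $s<\frac12$, no such $G$ exists when $id\leq6$. None exists for $(i,d)=(1,8)$ either. There \eqref{eq:exc} gives $s>\frac12-\frac1{2k}$, hence $c/k=\frac12$, while $k$ must be odd.

Suppose $E$ is semistable as in the lemma, with $x>0$ and $I(E)\subset[0,1)$. Take for $\Omega$ the points with $0\neq x\in I(E)$ lying on or above the tangents to $y=x^2/2$ at both ends of $I(E)$. We obtain
\begin{equation}\label{eq:inside}
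\text{a sheaf $G$ as above with }I(G)\subset I(E).
\end{equation}

\begin{lemma}\label{lem:mukai}
Each Mukai bundle $U$ of Section \ref{sec1.1} is stable whenever $b<\mu(U)$, and $U[1]$ is stable whenever $b>\mu(U)$.
\end{lemma}

\begin{proof}
Both are stable for $\alpha\gg0$. As $I(U)\subset[0,1)$, each of their walls meets $b\leq1$. Suppose one of them becomes strictly semistable. By (T3) and the proof of Lemma \ref{lem:min}, some factor has a strictly smaller interval. Then \eqref{eq:inside} gives $G$ satisfying \eqref{eq:exc}, with $2\leq k<v_0(U)$ and $I(G)\subset I(U)$. This is absurd if $U$ has rank two, and divisibility excludes it for $d=12,16$. For $d=22$ we would have $k=2$, so that $\max I(G)>0.76$, while $\max I(U)<0.62$.
\end{proof}

\begin{lemma}\label{lem:k3}
Let $i=1$, and assume that $d=2$, or $d=8$, or $X$ is a quartic. Put $\ell_1=\frac32x-1$ and $\ell_2=\frac34x-\frac14-\frac1d$. A semistable object of positive rank with $0<x<1$ and $y\geq0$ satisfies $y\leq\max(\ell_1,\ell_2)$.
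\end{lemma}

\begin{proof}
The points violating the claim form a convex set containing $(t,t^2/2)$ for $0<t<1$. Suppose the claim fails, and take $G$ from Lemma \ref{lem:min}. As $d\leq8$, we have $\max I(G)\geq1$.

We restrict to a very general K3 surface $S\in|H|$, by the method of \cite{Fe,Li2}. In $\Coh^0(X)$, the sheaf $G|_S$ is an extension of the stable objects $G(-1)[1]$ and $G$. As $\alpha\to0$ their slopes tend to $(x-y-\frac12)/(1-x)$ and $y/x$, and both limits lie in $[0,\frac12)$. A sheaf $F$ on $S$ has tilt slope $\mu(F)-\frac12$ on $X$. So the $\mu$-stable factors of $G|_S$ have slopes in $[\frac12,1)$. The point of $G$ is an average of their points. It is enough to show that these all satisfy $y\leq\ell_2$, or all satisfy $y\leq\ell_1$.

Consider a factor of rank $k$. Its Mukai square is even and at least $-2$. With the Hodge index theorem this gives
\[y\leq\frac{x^2}2-\frac1d+\frac1{dk^2},\]
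and the last term can be omitted unless the square is $-2$.

If $d=4$ or $8$, then $H$ is very ample, and $\mathrm{Pic}(S)=\mathbb ZH$ by the Noether--Lefschetz theorem. Write $x=c/k$. Then
\[\ell_2-\frac{x^2}2+\frac1d=\frac{(2c-k)(k-c)}{4k^2}\geq0.\]
If the square is $-2$, then $k$ is odd and the numerator is at least $1$. So $y\leq\ell_2$.

If $d=2$, then $\ell_1-x^2/2+\frac12\geq\frac18$ on $[\frac12,1]$. This gives $y\leq\ell_1$ for $k\geq2$. If $k=1$, then $c_1H=1$ and $c_1^2\leq0$. Equality would give a curve of degree one and arithmetic genus one, which is impossible as $|H|$ has no base points. So $y\leq-\frac12<\ell_1$.
\end{proof}

For $s>0$ put $\Gamma(\beta,s)=P'(\beta)+P(\beta)/s$.

\begin{prop}\label{prop:gamma}
Let $i=1$. Let $E$ be semistable of positive rank, with $I(E)=[\beta,\beta+2s]$, $0\leq\beta<\frac12$ and $s>0$. Then $\Gamma(\beta,s)\geq\gamma_X$.
\end{prop}

\begin{proof}
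Since $P(\beta)<0$, the function $\Gamma$ increases with $s$. For $s^2\leq2/d$ it also increases with $\beta$, because
\[sP''+P'\geq\tfrac2d-\tfrac1{24}-\tfrac{s^2}2>0.\]

\emph{Case 1: $X$ is as in Lemma \ref{lem:k3}.} Here $x=\beta+s$ and $y=\beta s+\beta^2/2\geq0$. If $x\geq1$ or $y\leq\ell_1$, then $s\geq\frac23(1-\beta)$. Hence
\[\Gamma\geq\frac1{12}-\frac{3\beta}8+\frac{\beta^2}4+\frac{1+2\beta}{2d(1-\beta)}\geq\frac1{12}+\frac1{2d}+\Big(\frac3{2d}-\frac38\Big)\beta+\frac{\beta^2}4\geq\gamma_X.\]
Otherwise $\ell_1<y\leq\ell_2$, which forces $d=8$. Then $s\geq(4\beta^2-6\beta+3)/(6-8\beta)$, and
\[\Gamma-\frac1{12}\geq\frac{2\beta^2(1-\beta)(2-\beta)}{3(4\beta^2-6\beta+3)}\geq0.\]

\emph{Case 2: $X$ is any other threefold, and $\beta+2s\geq1$.} Then
\[\Gamma\geq\frac1{12}-\frac\beta3+\frac{\beta^2}6+\frac{2\beta}{d(1-\beta)}.\]
This is at least $\frac1{12}$ for $d\leq6$. For $d=24$ it is at least $\frac1{48}+\frac1{16}(2\beta-1)^2$. Being affine in $1/d$, it is at least $\frac1{2d}\geq\gamma_X$ for $10\leq d\leq22$.

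\emph{Case 3: $\beta+2s<1$.} Take $G$ from \eqref{eq:inside}; in particular $d\geq10$. Define $s_0$ by $\Gamma(0,s_0)=\gamma_X$. The table shows that $s_0^2\leq2/d$. If $s\geq s_0$, monotonicity finishes the proof. Otherwise $s(G)\leq s<s_0$, and $G$ satisfies \eqref{eq:exc}. Together with $I(G)\subset[0,1)$, this leaves the following ranks.
\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccc}
d&10&12&14&16&18&22\\\hline
s_0&\frac37&\frac25&\frac38&\frac13&\frac13&0.2928\ldots\\
\text{bound from }s(G)<s_0&k\leq3&k\leq4&k\leq7&k\leq2&\text{none}&k\leq4\\
\text{possible }k&2&\text{none}&2&\text{none}&3\nmid k&2,\,3
\end{array}\]

Suppose $k=2$, or $k=3$ and $d=22$. Put $\sigma=s(G)$ and $a_\pm=\frac1k\pm\sigma$. Then $s\geq\sigma$ and $\beta+2s\geq a_+$. The value $\Gamma(a_-,\sigma)$ is $\frac1{2d}$ for $k=2$, and $(16-\sqrt{22})/594$ for $k=3$. Both are at least $\gamma_X$, which settles $\beta\geq a_-$. For $\beta\leq a_-$ it suffices to show that
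\[h(\beta)=(a_+-\beta)(P'(\beta)-\gamma_X)+2P(\beta)\geq0.\]
We have $h(a_-)\geq0$ and $h''=a_+-\beta>0$. Moreover $h'(a_-)=\gamma_X-\frac1{4d}-\frac1{24}<0$ for $k=2$, and $h'(a_-)=-0.086\ldots$ for $k=3$. So $h\geq0$ on $[0,a_-]$.

Finally suppose $d=18$ and $k\geq3$. Write $s(G)=\frac13-\eta$ and $s=\frac13-\epsilon$, so that $0<\epsilon\leq\eta\leq\frac1{5k^2}$. Since $3\nmid k$ and $\mu(G)\geq s(G)$, we have $\mu(G)\geq\frac13+\frac1{3k}\geq\frac13+5\eta$. Therefore $\beta\geq\mu(G)+s(G)-2s\geq6\epsilon$, and
\[36s\big(\Gamma-\tfrac1{36}\big)=\beta(6\beta^2-3\beta+1)-6\epsilon(3\beta^2-3\beta+1)\geq0.\qedhere\]
\end{proof}

\subsection{Proof of the inequality in Theorem \ref{thm:sharp}}

Write $\beta=\ob$ and $(v_0^\beta,\dots,v_3^\beta)(E)=(r,c,0,e)$, where $c>0$. Put $\gamma(E)=-e/c$. We use only that $E$ is $\nu_{\alpha,\beta}$-semistable for small $\alpha$. By \cite[Proposition 5.1.3]{BMT}, the derived dual, modified at finitely many points, gives such an object at $-\beta$ with numbers $(-r,c,0,e')$ and $e'\geq e$. After dualizing and twisting, we may thus assume $r\geq0$ and $0\leq\beta<1$.

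Let $G$ be a line bundle or a Mukai bundle with $\max I(G)-i<\beta<\min I(G)$. As in \cite{Li1}, comparing slopes gives $\Hom(G,E)=\Hom(E,G(-i)[1])=0$. By Serre duality, $\chi(G,E)\leq0$. Taking $G=\cO(1)$ and using \eqref{eq:hrr}, we get
\begin{equation}\label{eq:li}
\gamma(E)\geq P'(\beta)+P(\beta)\,r/c,\qquad\text{unless $i=1$ and $\beta=0$.}
\end{equation}

\emph{Index at least $2$.} Here \eqref{eq:li} gives $\gamma(E)\geq P'(\beta)\geq P'(0)$. This equals $\gamma_X$ unless $(i,d)=(2,5)$, which we now assume. If $\beta\geq\frac12$, then $P'(\beta)>\frac18$. So let $\beta<\frac12$, and put $w=\beta(1-\beta)$.

If $w<\frac1{10}$, then $\beta<\min I(U)$, so $\chi(U,E)\leq0$. We have $\chi(U,\cO(t))/(2d)=t(t+1)(2t+1)/12$. Thus \eqref{eq:li} holds with this polynomial in place of $P$, and $\gamma(E)\geq\frac1{12}$.

If $w\geq\frac1{10}$, we eliminate $r$ between \eqref{eq:li} and $\chi(\cO(2),E)\leq0$. This gives
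\[\gamma(E)\geq\frac{P(\beta)P'(\beta-1)-P(\beta-1)P'(\beta)}{P(\beta)-P(\beta-1)}=\frac{w^2/12+1/150}{1/5-w/2}\geq\frac1{20}.\]

\emph{Index $1$, $\beta>0$.} If $r=0$ or $\beta\geq\frac12$, then \eqref{eq:li} gives $\gamma(E)\geq\frac2d-\frac1{24}\geq\gamma_X$. Otherwise apply Proposition \ref{prop:gamma}, with $s=c/r$.

\emph{Index $1$, $\beta=0$.} The object $\cO[1]$ is simple in $\Coh^0(X)$, and $\Ext^1(\cO,\cO)=0$. Taking kernels of maps to $\cO[1]$ finitely many times, we find $E'\subset E$ with $\Hom(E',\cO[1])=0$. Its numbers are $(r',c,0,e)$ with $r'\geq0$. We also have $\Hom(\cO(1),E')=0$, so $\gamma(E)\geq P'(0)+P(0)r'/c$. This suffices if $r'=0$.

Let $r'>0$, and let $B$ be the last HN factor of $E'$ at $(\alpha,0)$. Every subobject of $E$ has $v_2\leq0$, so $v_2(B)\geq0$. The inequality $\nu_{\alpha,0}(B)\leq-\alpha^2r'/(2c)$ then gives $\alpha^2v_0(B)>2v_2(B)$ and $\mu(B)\leq c/r'$. From $\db(B)\geq0$ we get $2v_2(B)\leq\alpha c$. So $v_2(B)=0$ for small $\alpha$, by discreteness. Proposition \ref{prop:gamma}, applied to $B$, gives
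\[\gamma(E)\geq\Gamma(0,c/r')\geq\Gamma(0,\mu(B))\geq\gamma_X.\]
This proves the inequality.\qed

\subsection{Objects giving equality}

By (T1), an object with $v_2^\beta=0<v_1^\beta$ which is stable at $(\alpha,\beta)$ for all $\alpha>0$ is $\ob$-stable. Three constructions cover all the threefolds.

\emph{Mukai bundles.} They are $\ob$-stable by Lemma \ref{lem:mukai}. Since $\chi(U(-1))=0$, formula \eqref{eq:hrr} gives $\gamma(U)=\Gamma(x-s,s)$. This equals $1/(2id)$ in rank two. It equals $\frac1{24}$, $\frac1{48}$ and $(16-\sqrt{22})/594$ for $d=12,16,22$.

\emph{Objects with $v_1=1$.} Let $C$ be a curve of degree $d/2$ and arithmetic genus $g$. The sheaf $I_C(1)$ has $v_1=1$ and $v_2=0$. It is stable along $b=0$, because $v_1$ is minimal, and
\[\gamma(I_C(1))=\frac13-\frac i4+\frac{1-g}d.\]
Take a line for $(i,d)=(3,2),(2,2)$, and a conic for $(2,4)$. On a double quadric take the preimage of a line. For $(1,6)$ take the cubic curve cut out on a plane in the quadric containing $X$. For $(1,8)$ take the quartic curve cut out on a $\mathbf P^3$ in a singular quadric containing $X$. The last three curves have $g=1$. In each case we obtain $\gamma_X$.

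\emph{Objects with $v_1=2$.} On $\mathbf P^3$ and for $(i,d)=(1,2)$, take a basis of $H^0(\cO(1))$ and put $\epsilon=0$. On a cubic or a quartic, take a basis of the linear forms vanishing at a point of $X$ and put $\epsilon=1$. Let
\[E=\ker(\cO(1)^4\to\cO(2)).\]
It is reflexive, with $H^0(E(-1))=0$. It is $\mu$-stable, since a saturated destabilizing subsheaf would be a direct summand of $\cO(1)^4$. Its numbers are $(3,2,0,-\frac23+\frac\epsilon d)$, so $\gamma(E)=\frac13-\frac\epsilon{2d}=\gamma_X$.

For $(i,d)=(2,1)$ let $E=I_C(2)$, where $C$ is a smooth rational curve of degree two lying on no member of $|H|$. Then $v_2(E)=0$ and $\chi(E(-1))=0$, so $\gamma(E)=P'(0)=\frac56$. To find $C$, start from a smooth conic on a smooth $S\in|H|$. Its normal bundle $N$ in $X$ is an extension of $\cO_C(H)$ by $\cO_C$. So its deformations are unobstructed, and $H^0(N)\to H^0(\cO_C(H))$ is onto. The map $H^0(\cO_X(H))\to H^0(\cO_C(H))$ of three-dimensional spaces has its kernel spanned by the equation of $S$. By the surjectivity, its determinant has nonzero derivative along some deformation of $C$.

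In these five cases $E$ is stable at $(\alpha,0)$ for $\alpha\gg0$. At a first wall it would have a semistable subobject $A$ with $v_1=1$, $v_0>0$ and $v_2>0$. If $v_0(A)\geq2$, then $I(A)\subset(0,1)$, which \eqref{eq:inside} excludes since $id\leq6$. So $A=I_Z(1)$, and $Z$ is finite when $d=1$. The map $A\to E$ then extends to $\cO(1)$, contradicting $H^0(E(-1))=0$. Hence $E$ is $\ob$-stable, and Theorem \ref{thm:sharp} is proved.\qed

\section{Calabi--Yau case}\label{sec5}

Divisors with negative normal bundle are the known source of counterexamples in higher Picard number \cite{Sch2,MS}. We find one on an \'etale cover.

\begin{proof}[Proof of Proposition \ref{prop:cy}]
Braun \cite{Br} considers the toric fourfold defined by the face fan of the convex hull of the $24$ roots of $D_4$. He constructs a smooth anticanonical hypersurface $\widetilde X$ which misses the torus-fixed points and has a free action of $\mathrm{SL}(2,3)$. The quotient $\pi:\widetilde X\to X$ is a Calabi--Yau threefold with $h^{1,1}(X)=1$. Let $H$ be the restriction of the anticanonical class of the fourfold. It is ample and invariant, so it is numerically the pullback of an ample $\mathbb Q$-divisor on $X$.

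The anticanonical polytope has vertices $\pm e_j$ and $(\pm\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$, in the lattice they span. Each of its $24$ facets is equivalent to the octahedron with vertices $e_1$, $e_2$ and $(\frac12,\frac12,\pm\frac12,\pm\frac12)$. So each toric divisor is the threefold
\[x_1x_2=x_3x_4=x_5x_6\quad\text{in }\mathbf P^5.\]
Its Picard group is generated by $\cO(1)$, and it is singular only at torus-fixed points. It therefore meets $\widetilde X$ in an integral surface $S$, an intersection of two quadrics in $\mathbf P^4$. The $24$ surfaces add up to $H$, so $v_1(\cO_S)=\frac1{24}$. By adjunction $\cO_S(S)=\omega_S=\cO_S(-H)$. Hence
\[e^{-H/2}\ch(\cO_S)=S\,(1+H^2/24).\]
At $(\alpha,b)=(\frac14,\frac12)$, the sheaf $\cO_S$ has slope zero and $v_3^b=\frac1{24}v_1^b>\frac{\alpha^2}6v_1^b$.

It is semistable there. Indeed, let $A$ be its part of positive slope, and let $K=\ker(A\to\cO_S)$. By (T2),
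\[2\alpha\,v_0(A)\leq v_1(A)-v_1(K)\leq\tfrac1{24}.\]
So $A$ has rank zero and is a subsheaf of $\cO_S$. If it is nonzero, the quotient has dimension at most one and $f_b(A)\leq0$, a contradiction.

Now $\pi^*\pi_*\cO_S$ is the direct sum of the translates of $\cO_S$, so it is semistable of slope zero. Since $\pi^*$ is exact on the hearts and preserves the $v_j^b$, the sheaf $\pi_*\cO_S$ is semistable and violates BMT on $X$.
\end{proof}

\end{document}
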